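\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\def\m{\mathfrak{m}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\V{\mathcal{V}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\Kos{\mathsf{K}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\title{Rings of finite Cohen-Macaulay type in dimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
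We prove that a non-Gorenstein complete Cohen-Macaulay local ring of dimension at least three has finite Cohen-Macaulay type if and only if it is defined by the equations of the cubic scroll or of the Veronese surface. Thus, over a field, the two examples of Auslander and Reiten are the only ones. In dimension two, we prove that finite Cohen-Macaulay type is equivalent to being log terminal. Neither theorem needs an assumption on the characteristic or the residue field. Together they extend the classification of Auslander, Esnault and Tomonaga beyond dimension two and beyond characteristic zero. They also imply the Eisenbud-Herzog conjecture on minimal multiplicity for excellent local rings.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Known results}
A Cohen-Macaulay local ring $(R,\m,k)$ has \emph{finite Cohen-Macaulay type} if there are only finitely many indecomposable maximal Cohen-Macaulay $R$-modules up to isomorphism. Assume that $R$ is complete. If $R$ is Gorenstein, this condition forces it to be a hypersurface \cite{Her}. Over an algebraically closed field, the hypersurfaces which occur are the simple singularities \cite{BGS,GK,Kn}.

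In dimension two and equicharacteristic zero, the rings of finite Cohen-Macaulay type were determined by Auslander \cite{Aus} and Esnault \cite{Esn} for algebraically closed $k$, and by Tomonaga in general.

\begin{Thm}\cite{Tom}\label{tom}
A two-dimensional complete Cohen-Macaulay local ring with residue field $k$ of characteristic zero has finite Cohen-Macaulay type if and only if it is isomorphic to $l[[x,y]]^G$ for a finite Galois extension $l/k$ and a finite subgroup $G\subseteq GL_2(l)\rtimes\operatorname{Gal}(l/k)$.
\end{Thm}

This leaves two problems. The first concerns dimension at least three. Auslander and Reiten \cite{AR} found two non-Gorenstein examples there, both of dimension three, and showed that scrolls and rings of invariants give no others. Eisenbud and Herzog \cite{EH} showed that there are no others among standard graded rings over $\mathbb{C}$. For general local rings the question has remained open. So has the Eisenbud-Herzog conjecture that finite Cohen-Macaulay type implies minimal multiplicity in dimension at least two; see \cite[Conjecture 7.21]{LW} and the recent discussion in \cite{KT}.

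The second problem concerns residue characteristic $p>0$. Over an algebraically closed field, finite Cohen-Macaulay type is known for rational double points \cite{AV} and for $F$-regular surface singularities, which include the log terminal ones when $p\geq7$ \cite{LY}. For rational double points of mixed characteristic with $p\geq7$, see \cite{CMPST}. In the other direction, rings with a non-commutative crepant resolution are known to be log terminal in characteristic zero \cite{IY,SV}.

\subsection{Dimension at least three}
Consider the matrices
\[
\Phi_{\rm S}=\begin{pmatrix}X_1&X_2&X_4\\X_2&X_3&X_5\end{pmatrix},\qquad
\Phi_{\rm V}=\begin{pmatrix}X_1&X_2&X_4\\X_2&X_3&X_5\\X_4&X_5&X_6\end{pmatrix}.
\]
Their ideals $I_2(\Phi)$ of $2\times2$ minors define the cubic scroll in $\PP^4$ and the Veronese surface in $\PP^5$. Our first result solves the first problem.

\begin{Thm}\label{high}
Let $(R,\m,k)$ be a complete Cohen-Macaulay local ring with $\dim R\geq3$ which is not Gorenstein. The following conditions are equivalent.
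\begin{enumerate}
\item $R$ has finite Cohen-Macaulay type.
\item $\gr_\m R\cong k[X]/I_2(\Phi)$ as graded $k$-algebras, where $\Phi=\Phi_{\rm S}$ or $\Phi_{\rm V}$.
\item $R\cong Q/I_2(\Phi)$, where $\Phi=\Phi_{\rm S}$ or $\Phi_{\rm V}$, and the $X_i$ occurring in $\Phi$ form a regular system of parameters of a complete regular local ring $Q$.
\end{enumerate}
In particular, in dimension at least four, finite Cohen-Macaulay type implies Gorenstein.
\end{Thm}

Combined with the known results on hypersurfaces, this finishes the classification in dimension at least three over perfect fields, and so over all fields allowed in Theorem \ref{tom}.

\begin{Cor}\label{perfect}
Let $R$ be a singular complete Cohen-Macaulay local ring with $\dim R\geq3$ and with a perfect coefficient field $k$. Then $R$ has finite Cohen-Macaulay type if and only if either $R\widehat\otimes_k\bar k$ is a simple hypersurface singularity, or $R\cong k[[X]]/I_2(\Phi)$ with $\Phi=\Phi_{\rm S}$ or $\Phi_{\rm V}$.
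\end{Cor}

The proof of Theorem \ref{high} runs as follows. To a branch of the generic curve section of $\Spec R$ we attach a maximal Cohen-Macaulay module, by the approximation construction of Auslander and Buchweitz \cite{AB}. The branch moves, but under the finiteness assumption the module cannot. Differentiating the construction then produces anticanonical sections of small order (Proposition \ref{key}). On the exceptional divisor of the normalized blow-up of $\m$, they give a generically finite linear system of degree two. An inequality of Hodge type now yields $e^{d-2}\leq2^{d-1}$ for the multiplicity $e$ and the dimension $d$.

\subsection{Dimension two}
Our second result solves the second problem.

\begin{Thm}\label{two}
A two-dimensional complete Cohen-Macaulay local ring has finite Cohen-Macaulay type if and only if it is normal and log terminal.
\end{Thm}

This includes the characteristics $2$, $3$ and $5$, mixed characteristic and imperfect residue fields. For necessity, we extend almost split sequences to a birational model by means of reduced traces. For sufficiency, we restrict modules to an exceptional curve, in the spirit of \cite{AV,Kah}. We then use elementary modifications as in \cite{Lan}, and slope arguments familiar from weighted projective lines \cite{GL}.

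\begin{Cor}\label{EHconj}
An excellent Cohen-Macaulay local ring of dimension at least two and of finite Cohen-Macaulay type has minimal multiplicity.
\end{Cor}

One case is not classified here: hypersurfaces of dimension at least three which have mixed characteristic or an imperfect residue field. For these we prove only that finite Cohen-Macaulay type forces multiplicity at most two.

\section*{Conventions}
Unless stated otherwise, $(R,\m,k)$ is a complete Cohen-Macaulay local ring of dimension $d\geq2$ and multiplicity $e$, with canonical module $\omega$. Minimal multiplicity means $e=\dim_k\m/\m^2-d+1$. If $e\leq2$, then $R$ is a hypersurface of minimal multiplicity. The category of maximal Cohen-Macaulay modules is $\CM R$. A morphism in it is \emph{radical} if it lies in the Jacobson radical of this category. We put $(-)^*=\Hom_R(-,R)$ and $(-)^\vee=\Hom_R(-,\omega)$, and write $\mathbb{D}$ for Matlis duality and $\ell$ for length.

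\section{Preliminaries}

\subsection{Almost split sequences}
We use the following standard facts; see \cite[Chapters 7, 11, 13]{LW} and \cite[Chapters 2--5]{Yos}.
\begin{enumerate}
\item[(A1)] If $R$ has finite Cohen-Macaulay type, then it is regular on the punctured spectrum. In particular, it is a normal domain.
\item[(A2)] Let $X\in\CM R$ be locally free on the punctured spectrum. Let $\tau X$ be $(\Omega^{d-2}X^*)^\vee$ with all summands $\omega$ removed. Then
\[\Ext^1_R(N,\tau X)\cong\mathbb{D}\,\underline{\Hom}_R(X,N)\]
functorially in $N\in\CM R$. If $X$ is indecomposable and not free, there is an almost split sequence $0\to\tau X\to\theta X\to X\to0$.
\item[(A3)] There is a surjection $\theta R\to\m$ with $\theta R\in\CM R$ whose kernel has a finite resolution by modules in $\add\omega$. Every map from $\CM R$ to $\m$ factors through any such surjection. We choose it minimal.
\end{enumerate}
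The indecomposable summands of $\theta X$ are the sources of the irreducible maps to $X$. The next lemma is a form of Auslander's criterion for finite type.

\begin{Lem}\label{crit}
Let $M\in\CM R$ with $\omega\in\add M$. Suppose that there is a radical map $M_1\to M$ with $M_1\in\add M$ through which every radical map from $\CM R$ to $M$ factors. Then $\CM R=\add M$.
\end{Lem}
\begin{proof}
Let $N\in\CM R$ be indecomposable and not in $\add M$. All maps $N\to M$ are radical, so $\Hom_R(N,M)=\rad\End_R(M)\cdot\Hom_R(N,M)$. Nakayama's lemma gives $\Hom_R(N,M)=0$, contradicting $N^\vee\neq0$.
\end{proof}

\subsection{Base change and connections}

\begin{Lem}\label{ascent}
Let $R\to(R',\m',k')$ be a flat local homomorphism of complete local rings with $\m R'=\m'$ and $k'/k$ separable, not necessarily algebraic. If $\CM R=\add M$, then $\CM R'=\add(M\otimes_RR')$.
\end{Lem}
\begin{proof}
Write $(-)'=-\otimes_RR'$. By separability, $\rad\End_{R'}(N')=(\rad\End_R(N))'$ for all $N\in\CM R$. Hence $(\theta X)'\to X'$ is radical for each indecomposable $X\in\CM R$. By Lemma \ref{crit}, it suffices to show that every radical map $h\colon N\to X'$ in $\CM R'$ factors through it. For $X=R$ this follows from (A3) over $R'$.

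Let $X\not\cong R$. The formation of $\tau X$ commutes with base change up to summands $\omega'$. So (A2) over $R'$ identifies the class of $0\to(\tau X)'\to(\theta X)'\to X'\to0$ with a functional $\lambda$ on $\underline{\End}_{R'}(X')$. This class is killed by $(\rad\End_R(X))'$, so $\lambda$ vanishes on the radical. Its pullback along $h$ is the functional $\varphi\mapsto\lambda(h\varphi)$, which is zero.
\end{proof}

\begin{Cor}\label{conn}
In the situation of Lemma \ref{ascent}, let $\partial$ be an $R$-linear derivation of $R'$. Then every $E\in\CM R'$ has a \emph{connection} along $\partial$, that is, an additive map $\nabla\colon E\to E$ with $\nabla(rx)=\partial(r)x+r\nabla(x)$.
\end{Cor}
\begin{proof}
The module $E$ is a summand of some $M^{\oplus i}\otimes_RR'$. Compose $1\otimes\partial$ with the inclusion and the projection.
\end{proof}

\section{Anticanonical sections along the generic curve}\label{curve}

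In this section we assume the following.
\begin{enumerate}
\item[(H)] $R$ has finite Cohen-Macaulay type, $n:=d-1\geq2$, and $k$ is infinite.
\end{enumerate}
Let $K$ be the fraction field of $R$. We regard $\omega$ as a fractional ideal and put $\omega^{-1}=R:_K\omega$.

\subsection{The generic curve section}
Choose a minimal reduction $(x_0,\dots,x_n)$ of $\m$. For indeterminates $z_1,\dots,z_n$, put
\[R(z):=R[z]_{\m R[z]},\qquad y_a:=z_ax_0-x_a,\qquad C:=R(z)/(y_1,\dots,y_n).\]
As $x_0,\dots,x_n$ is a regular sequence, $R[z]/(y)=R[x_1/x_0,\dots,x_n/x_0]\subseteq K$. Thus $(C,\m_C)$ is a one-dimensional excellent local domain with residue field $k(z)$, and $\ell(C/x_0C)=e$. It has the canonical module $\omega_C:=\omega C$, and it is Gorenstein if and only if $R$ is.

Let $\bar C$ be the normalization of $C$, and let $\V$ be the set of normalized discrete valuations of $K$ given by its maximal ideals. These correspond to the exceptional prime divisors of the normalized blow-up of $\m$. In particular, $\V$ does not depend on the reduction.

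For $v\in\V$, let $\kappa_v$ be the residue field and let $\xi_a\in\kappa_v$ be the residue of $x_a/x_0$. For a fractional ideal $I$, let $v(I)$ be the least value of $v$ on $I$. Put $\omega_{\bar C}:=\omega_C:_K\bar C$ and
\[m_v:=v(\m)=v(x_0),\qquad f_v:=[\kappa_v:k(\xi)],\qquad\rho_v:=v(\omega_{\bar C})+v(\omega^{-1}).\]
Then $e=\sum_vm_vf_v$. Finally, fix $\sigma_v\in\omega^{-1}$ with $v(\sigma_v)=v(\omega^{-1})$, and let $\Lambda_v$ be the image of $\sigma_v^{-1}\omega^{-1}$ in $\kappa_v$. This is a finite-dimensional $k$-subspace containing $1$, and it does not involve the reduction.

\subsection{The main estimate}

\begin{Prop}\label{key}
Under {\rm(H)}, the following assertions hold for each $v\in\V$.
\begin{enumerate}
\item $\rho_v\leq2m_v$.
\item If $\rho_v=2m_v$, then every $k$-derivation of $\kappa_v$ which kills $\Lambda_v$ also kills $\xi_1,\dots,\xi_n$.
\end{enumerate}
\end{Prop}
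\begin{proof}
Write $m=m_v$ and $b=v(\omega_{\bar C})$. Fix $a\in\{1,\dots,n\}$. Since $n\geq2$, we can also fix an index $a'\neq a$.

\emph{Step 1. Coordinates.}
Let $R'$ be the completion of $R(z)$, let $\omega'=\omega\otimes_RR'$, and let $\partial$ be the continuous extension of $\partial/\partial z_{a'}$ to $R'$. Let $T$ be the completed valuation ring of $v$, with uniformizer $t$ and fraction field $L$. By excellence, $R'/(y)=\widehat C$ is reduced and $T$ is a factor of its normalization. So $T$ is a Cohen-Macaulay $R'$-module of dimension one.

Put $O:=T[[u_1,\dots,u_n]]\subseteq O':=L[[u_1,\dots,u_n]]$. The inclusion $R\subseteq T$ and the assignments $z_i\mapsto x_i/x_0+u_i$ define a local homomorphism $R'\to O$ which lifts $R'\to T$. It sends $y_i$ to $x_0u_i$ and the maximal ideal $\m R'$ into $t^mO$. It is compatible with $\partial$ if we let $\partial$ act on $O'$ as $\partial/\partial u_{a'}$.

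The localization of $R'$ at $\Ker(R'\to T)$ is regular, with parameters $y$ and residue field $L$. Hence its completion is $O'$, and $O'$ is flat over $R'$. We identify $\omega'\otimes O'$ with $O'$ through $\omega\subseteq K$.

\emph{Step 2. A matrix of anticanonical sections.}
Let $(G,d_G)$ be the minimal free resolution of $T$ over $R'$. The complex $G^\vee=\Hom_{R'}(G,\omega')$ has cohomology only in degree $n$, namely
\[T^\dagger:=\Ext^n_{R'}(T,\omega')=\Hom_{\widehat C}(T,\omega'/y\omega')=\omega_{\bar C}T=t^bT.\]
This identification is induced by a chain map $\gamma\colon\Kos(y)\to G$ from the Koszul complex, lifting $\widehat C\to T$.

Let $W:=\Ker(G_n^\vee\to G_{n+1}^\vee)=(\Omega^nT)^\vee\in\CM R'$. Choose a finite free module $F$ with a surjection onto $T^\dagger$ which sends a basis vector $\epsilon$ to $t^b$. Lift it to $\pi\colon F\to W$, and put
\[E:=\{(p,q)\in G_{n-1}^\vee\oplus F\mid d_G^\vee p=\pi q\}.\]
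This is the kernel of a surjection onto $W$, so $E\in\CM R'$. We have maps
\[G_{n-2}^\vee\xrightarrow{\ f\ }E\xrightarrow{\ g\ }F,\qquad f(p)=(d_G^\vee p,0),\quad g(p,q)=q.\]
Here $gf=0$, and the image of $g$ lies in $\Ker(F\to T^\dagger)$.

By Corollary \ref{conn}, these three modules have connections $\nabla$ along $\partial$. On $F$ we take the one which kills the basis. The maps $f':=\nabla f-f\nabla$ and $g':=\nabla g-g\nabla$ are $R'$-linear, and $gf=0$ gives
\[\Sigma:=g'f=-gf'\colon G_{n-2}^\vee\longrightarrow F.\]
Since $G_{n-2}^\vee$ is a direct sum of copies of $\omega'$, the map $\Sigma$ is a matrix with entries in $\omega^{-1}\otimes_RR'$.

\emph{Step 3. Comparison with the Koszul complex of $u$.}
The differentials of $G\otimes O$ are divisible by $t^m$. After dividing them by $t^m$, we still have a complex of free $O$-modules augmented to $T$, because $T$ has no $t$-torsion. Lift the augmentation to a chain map into the resolution $\Kos(u;O)$ of $T$, and multiply its $i$-th component by $t^{im}$. We obtain a chain map $\beta\colon G\otimes O\to\Kos(u;O)$ over $T$ such that $\beta_i$ is divisible by $t^{im}$.

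The composite $\beta\gamma$ is homotopic to the map $\Kos(y;O)\to\Kos(u;O)$ which is multiplication by $x_0^i$ in degree $i$. Hence, over $O'$, the transpose of $\beta$ sends the standard generator of the $n$-th cohomology to $x_0^n\in L=T^\dagger\otimes O'$.

From now on we extend all modules, maps and connections to $O'$. Multiply the transpose of $\beta$ by $t^bx_0^{-n}$, and use the self-duality of $\Kos:=\Kos(u;O')$. This gives a chain map with components
\[j_i\colon\Kos_i\longrightarrow G_{n-i}^\vee\otimes O'\]
such that $j_0(1)$ has cohomology class $t^b$. The entries of $j_2$ lie in $t^{b-nm+(n-2)m}O$. So, writing $e_1,\dots,e_n$ for the basis of $\Kos_1$, we have
\begin{equation}\label{w}
w:=j_2(e_a\wedge e_{a'})\ \text{ has entries in }t^{b-2m}O.
\end{equation}
As $\pi\epsilon$ also has class $t^b$, we can write $j_0(1)-\pi\epsilon=d_G^\vee h$. Then the elements $\eta_i:=(j_1(e_i)-u_ih,\ u_i\epsilon)$ lie in $E\otimes O'$ and satisfy
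\begin{equation}\label{eta}
g(\eta_i)=u_i\epsilon,\qquad f(w)=u_a\eta_{a'}-u_{a'}\eta_a.
\end{equation}
Finally, let $\alpha$ be a row vector over $O$ which lifts $F\to T^\dagger\xrightarrow{t^{-b}}T$ and satisfies $\alpha(\epsilon)=1$. Then $\alpha g\equiv0$ modulo $(u)$.

\emph{Step 4. Proof of {\rm(1)}.}
By \eqref{eta}, we have $g'(\eta_i)=\partial(u_i)\epsilon-g(\nabla\eta_i)$. So $\alpha g'(\eta_i)\equiv\partial(u_i)$ modulo $(u)$. Moreover $\Sigma w=u_ag'(\eta_{a'})-u_{a'}g'(\eta_a)$ and $\alpha\Sigma=-\alpha gf'$. Therefore
\begin{equation}\label{three}
\alpha\Sigma\equiv0,\quad\Sigma w\equiv0\pmod{(u)},\qquad\alpha\Sigma w\equiv u_a\pmod{(u)^2}.
\end{equation}
The entries of $\Sigma$ lie in $\sigma_vO$. By \eqref{w}, we get $\alpha\Sigma w\in t^{\rho_v-2m}O$. The coefficient of $u_a$ in this power series is $1$, so $\rho_v\leq2m$.

\emph{Step 5. Proof of {\rm(2)}.}
Assume $\rho_v=2m$. The matrices $\alpha$, $\sigma_v^{-1}\Sigma$ and $t^{2m-b}w$ have entries in $O$. Let $\bar\alpha$, $\bar\Sigma$ and $\bar w$ be their images over $O/tO=\kappa_v[[u]]$. By \eqref{three}, both $\bar\alpha\bar\Sigma$ and $\bar\Sigma\bar w$ vanish modulo $(u)$, and $\bar\alpha\bar\Sigma\bar w\equiv cu_a$ modulo $(u)^2$ with $c\in\kappa_v^\times$.

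Let $\vartheta$ be a $k$-derivation of $\kappa_v$ killing $\Lambda_v$. Extend it continuously to $\kappa_v[[u]]$ by $\vartheta(u_i)=-\vartheta(\xi_i)$. The image of $R'$ in $\kappa_v[[u]]$ is the field $k(\xi_1+u_1,\dots,\xi_n+u_n)$, which is killed by $\vartheta$. The entries of $\bar\Sigma$ are linear combinations of elements of $\Lambda_v$ over this field, so $\vartheta(\bar\Sigma)=0$. Modulo $(u)$, we conclude that
\[-c\,\vartheta(\xi_a)\equiv\vartheta(\bar\alpha\bar\Sigma\bar w)=\vartheta(\bar\alpha)\,\bar\Sigma\bar w+\bar\alpha\bar\Sigma\,\vartheta(\bar w)\equiv0.\]
Since $a$ was arbitrary, this proves (2).
\end{proof}

\subsection{The case of equality}
A length count shows that the estimate is an equality as soon as $e\geq3$.

\begin{Prop}\label{equal}
Assume {\rm(H)} and $e\geq3$.
\begin{enumerate}
\item For each $v\in\V$, the field $\kappa_v$ is generated over $k$ by the residues of the elements of $x_0^{-1}\m$, and it is finite over $k(\Lambda_v)$.
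\item $R$ is not Gorenstein and has minimal multiplicity.
\item If $\sigma\in\omega^{-1}$ satisfies $v(\sigma)=v(\omega^{-1})$ for all $v\in\V$, then $R/\sigma\omega$ has multiplicity at most two.
\end{enumerate}
\end{Prop}
\begin{proof}
Take $\sigma$ as in (3); it exists since $k$ is infinite. Put $\delta=\ell(\bar C/C)$. By duality, $\delta=\ell(\omega_C/\omega_{\bar C})$. The chain $\sigma\omega_{\bar C}\subseteq\sigma\omega_C\subseteq C\subseteq\bar C$ and Proposition \ref{key}(1) give
\begin{equation}\label{length}
\ell(C/\sigma\omega_C)=\sum_vf_v\rho_v-2\delta\leq2e-2\delta.
\end{equation}
The $C$-module $C_1:=x_0^{-1}\m_C$ lies between $C$ and $\bar C$, and $\ell(C_1/C)=e-1$. Thus $\delta\geq e-1$.

Suppose that $R$ is not Gorenstein. Then $\sigma\omega_C\neq C$. Also $\sigma\omega_C\neq\m_C$, since otherwise $\m_C:\m_C=C$ and $C$ would be regular. So \eqref{length} forces
\[\ell(C/\sigma\omega_C)=2,\qquad C_1=\bar C,\qquad\rho_v=2m_v\ \text{ for all }v.\]

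Suppose that $R$ is Gorenstein. Then $C_1$ is not a ring, since otherwise $\m_C^2=x_0\m_C$ and $C/x_0C$ would have a socle of length $e-1\geq2$. Hence $\delta\geq e$. Now \eqref{length} forces $\delta=e$ and $\rho_v=2m_v$ for all $v$. As $\ell(\bar C/C_1)=1$, the ring $\bar C$ is generated by $C_1$.

In both cases we obtain the first assertion of (1), and $\rho_v=2m_v$ holds for every choice of the reduction. Let $\vartheta$ be a $k$-derivation of $\kappa_v$ killing $\Lambda_v$, and let $x\in\m$. For a unit $c\in R$ with general residue, $(x_0,x_1+cx,x_2,\dots,x_n)$ is again a reduction of $\m$. Proposition \ref{key}(2), applied to both reductions, shows that $\vartheta$ kills the residue of $x/x_0$. Hence $\vartheta=0$. A finitely generated field extension without nonzero derivations is finite, so (1) follows.

If $R$ were Gorenstein, we would have $\Lambda_v=k$. This contradicts (1), since $\kappa_v$ has transcendence degree $n$ over $k$. So we are in the first case. Then $\m_C^2=x_0\m_C$, whence $\m^2\subseteq(x_0,\dots,x_n)$, which proves (2).

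Finally, $R/\sigma\omega$ has dimension $n$, and $y_1,\dots,y_n$ is a system of parameters of $R(z)/\sigma\omega R(z)$ of colength $\ell(C/\sigma\omega_C)=2$. This proves (3).
\end{proof}

\section{Rings of finite Cohen-Macaulay type of dimension at least three}

\subsection{The tangent cone}
We first prove (1)$\Rightarrow$(2) of Theorem \ref{high}.

\begin{Prop}\label{plane}
Assume {\rm(H)} and $e\geq3$. Then $d=3$ and $e\leq4$. Moreover, $A:=\gr_\m R$ is a domain, and there is a birational map $\PP^2_k\dashrightarrow\Proj A\subseteq\PP^{e+1}_k$ given by quadrics.
\end{Prop}
\begin{proof}
Let $Y\to\Spec R$ be the normalized blow-up of the fractional ideal $\m\omega^{-1}$. By (A1), it is an isomorphism over the punctured spectrum. The sheaves $H:=\m\O_Y=\O_Y(-Z)$ and $M:=\omega^{-1}\O_Y$ are invertible and globally generated. Each $v\in\V$ corresponds to a component $E_v$ of $Z$, of multiplicity $m_v$ and with function field $\kappa_v$. We take intersection numbers over $k$.

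The sections $x_0,\dots,x_n$ of $H$ define a morphism $E_v\to\PP^n_k$ of degree $f_v$, so $(H^n\cdot E_v)=f_v$. By Proposition \ref{equal}(1), the morphism on $E_v$ defined by $\omega^{-1}$ is generically finite, so $(M^n\cdot E_v)\geq1$. Put $g_v:=(H^{n-1}\cdot M\cdot E_v)$. The Khovanskii-Teissier inequality for nef divisors gives
\begin{equation}\label{KT}
g_v^{\,n}\geq f_v^{\,n-1}(M^n\cdot E_v)\geq f_v^{\,n-1}.
\end{equation}
This inequality holds over an algebraically closed field of any characteristic \cite[Section 1.6.A]{Laz}. It applies over $k$ because the components of $E_v\otimes_k\bar k$ are conjugate and have equal multiplicities.

Choose $\sigma\in\omega^{-1}$ which, as a section of $M$, vanishes identically on no component of $Z$. It satisfies the condition in Proposition \ref{equal}(3). Its zero divisor $\Delta$ is proper and birational over $\Spec R/\sigma\omega$. So the multiplicity of $R/\sigma\omega$ is the degree of $\Delta\cap Z$ with respect to $H$ (see \cite{Ram}), which is $(H^{n-1}\cdot M\cdot Z)$. Every component of $Z$ contributes a nonnegative number. Therefore
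\[\sum_vm_vg_v\leq2.\]

If $g_v=1$ for all $v$, then $f_v=1$ for all $v$ by \eqref{KT}, and $e=\sum m_v\leq2$, contrary to our assumption. Hence $\V$ has a single element $v$, with $m_v=1$, $g_v=2$ and $f_v=e$. Now \eqref{KT} reads
\[2^n\geq e^{n-1}(M^n\cdot E_v).\]
As $e\geq3$, this forces $n=2$, $e\leq4$ and $(M^2\cdot E_v)=1$. Thus $\omega^{-1}$ maps $E_v$ birationally onto a surface of degree one. In other words, we have a birational morphism $\varphi\colon E_v\to\PP^2_k$ with $\varphi^*\O(1)=M|_{E_v}$.

Since $R$ has minimal multiplicity, $\dim_kA_1=e+2$ and $A$ is Cohen-Macaulay \cite{Sal}. So $A$ is free of rank $e$ over $k[x_0,x_1,x_2]$. Consider the graded homomorphism $A\to\kappa_v[x_0]$ which sends the class of $r\in\m^i$ to $x_0^i$ times the residue of $r/x_0^i$. Invert the nonzero homogeneous elements of $k[x_0,x_1,x_2]$. By Proposition \ref{equal}(1), the map becomes a surjection between free modules of rank $e$. Hence it is injective, $A$ is a domain, and $E_v\to\Proj A$ is birational.

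Composing with $\varphi^{-1}$, we obtain a birational map $\PP^2_k\dashrightarrow\Proj A$. Restriction to a general line shows that it is given by forms of degree $(H\cdot M\cdot E_v)=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}, $(1)\Rightarrow(2)$]
We have $e\geq3$, as $R$ is not Gorenstein. Assume first that $k$ is infinite. By Proposition \ref{plane}, $A=\gr_\m R$ is isomorphic to the algebra generated by $e+2$ linearly independent ternary quadrics. If $e=4$, they span all quadrics and $A\cong k[X]/I_2(\Phi_{\rm V})$.

If $e=3$, the five quadrics have a common zero, since otherwise $\Proj A$ would have degree four. This closed point imposes only one condition on quadrics, so it is $k$-rational. Moving it to $(0:0:1)$, we get $A\cong k[X]/I_2(\Phi_{\rm S})$.

If $k$ is finite, apply Lemma \ref{ascent} to the completed strict henselization of $R$. It follows that $A\otimes_k\bar k$ is one of the two algebras. In either case $\omega_{\Proj A}^{-1}(-1)$ becomes, over $\bar k$, the pullback of $\O(1)$ under the birational morphism to $\PP^2$. This sheaf is defined over $k$, so it gives a birational morphism $\Proj A\to\PP^2_k$ whose inverse is given by quadrics. We conclude as before.
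\end{proof}

\subsection{Lifting the equations}
This is the usual argument that a cone without first order deformations of positive degree is determined by its initial forms.

\begin{proof}[Proof of Theorem \ref{high}, $(2)\Rightarrow(3)$]
Write $A=k[X_1,\dots,X_r]/I$, where $I$ is generated by the minors $q_i\in\ZZ[X]$ of $\Phi$, and put $P=\Proj A$. For $j\geq1$, we have $H^1(\O_P(j))=0=H^1(T_P(j))$. On $\PP^2$ this follows from the Euler sequence. On the scroll, with negative section $\Gamma$ and fibre $F$, we have $\O_P(1)=\O(\Gamma+2F)$, and $T_P$ is an extension of $\O(2F)$ by $\O(2\Gamma+F)$. After twisting by $\O_P(j)$, both terms are nef line bundles on a toric surface and have no $H^1$.

Let $N_P$ be the normal bundle. The kernel of $\O_P(1)^r\to N_P$ is an extension of $T_P$ by $\O_P$, so $A_{j+1}^r\to H^0(N_P(j))$ is surjective. Hence every homomorphism $I\to A$ of degree $j\geq1$ has the form $q\mapsto\sum_sh_s\,\partial q/\partial X_s$ with $h_s\in A_{j+1}$.

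Let $x=(x_1,\dots,x_r)$ be generators of $\m$ lifting the $X_s$, and suppose that all $q_i(x)$ lie in $\m^{j+2}$. This holds for $j=1$. Since $\ZZ[X]/(q_i)$ is flat over $\ZZ$, the relations among the $q_i$ over $k$ are generated by homogeneous relations over $\ZZ$. These also hold in $R$. Thus sending $q_i$ to the class of $q_i(x)$ in $A_{j+2}$ defines a homomorphism $I\to A$ of degree $j$. Take $h_s$ as above and subtract from $x_s$ a lift of $h_s$ in $\m^{j+1}$. Then all $q_i(x)$ lie in $\m^{j+3}$.

In the limit we obtain generators of $\m$ with $q_i(x)=0$. By Cohen's theorem, they are the images of a regular system of parameters under a surjection $Q\to R$ from a complete regular local ring. The composite of the surjections $A\to\gr(Q/I_2(\Phi))\to\gr_\m R$ is bijective, so $Q/I_2(\Phi)\cong R$.
\end{proof}

\subsection{Almost split sequences over the two rings}
The following sequences are those of Auslander and Reiten \cite{AR}. We check that they are almost split over an arbitrary $Q$.

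\begin{proof}[Proof of Theorem \ref{high}, $(3)\Rightarrow(1)$]
The ring $\ZZ[X]/I_2(\Phi)$ is the degree zero part of the following graded ring $S^\ZZ$.
\begin{enumerate}
\item[(V)] $S^\ZZ=\ZZ[a_1,a_2,a_3]$, graded by $\ZZ/2$, with all variables of degree $1$. The $X_i$ are the quadratic monomials.
\item[(S)] $S^\ZZ=\ZZ[a_1,a_2,b,c]$, graded by $\ZZ$, with degrees $1,1,-1,-2$. The $X_i$ are $a_1^2c,\ a_1a_2c,\ a_2^2c,\ a_1b,\ a_2b$.
\end{enumerate}
Each $S^\ZZ_j$ is a finitely generated $\ZZ$-free graded module over the standard graded ring $\ZZ[X]$. A graded free resolution of such a module stays exact under $-\otimes_\ZZ k$. It therefore stays exact under $-\otimes_{\ZZ[X]}Q$, as one sees by passing to the associated graded complex. So this functor preserves exact sequences of such modules.

Put $S_j=S_j^\ZZ\otimes_{\ZZ[X]}Q$. Then $S_0=R$. Also $S_1=\omega$, since the dual of the resolution of $S_0^\ZZ$ resolves $S_1^\ZZ$. The ring $R$ is a three-dimensional isolated singularity, because $\Proj\gr_\m R$ is a smooth surface. On the punctured spectrum, $S_j$ is the $j$-th power of the invertible sheaf $\omega$. In case (S), the pairs $(a_1,a_2)$, $(b,c)$ and $(b^2,c)$ give exact sequences
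\begin{gather*}
0\to S_{-1}\to R^2\to S_1\to0,\qquad0\to S_2\to R\oplus S_1\to S_{-1}\to0,\\
0\to S_2\to R^2\to S_{-2}\to0.
\end{gather*}
Thus $S_{-1},S_2\in\CM R$, and $S_{-2}$ is reflexive. In both cases, $S_j^*=S_{-j}$ and $S_j^\vee=S_{1-j}$ for $-1\leq j\leq2$.

The module $S_{-1}$ has three minimal generators. So $N:=\Omega S_{-1}\in\CM R$ has rank two and determinant $\omega$, whence $N^\vee\cong N$. The module $\Ext^1_R(S_{-1},R)$ has finite length, and it vanishes because $S_{-1}^*$ has depth three. Hence $N$ has no free summand, and (A2) gives $\tau\omega=N$.

As $S_1S_{-1}=\m$, we have $\underline{\End}_R(\omega)=k$. So every nonsplit extension of $\omega$ by $N$ is almost split, and so is its canonical dual. We obtain the almost split sequences
\[
\begin{array}{lll}
{\rm(V)}&0\to N\to R^3\to\omega\to0,&0\to R\to\omega^3\to N\to0,\\
{\rm(S)}&0\to N\to S_2\oplus R^2\to\omega\to0,\quad&0\to R\to S_{-1}\oplus\omega^2\to N\to0.
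\end{array}
\]
In case (S) the map onto $\omega$ is $(b,a_1,a_2)$. Its kernel is $N$ because, over $\ZZ$, the first coefficient of a relation among the generators $b,a_1c,a_2c$ of $S_{-1}$ is divisible by $c$.

In case (S), we also have $\tau S_2=(\Omega S_{-2})^\vee=S_{-1}$ and $\tau S_{-1}=(\Omega S_1)^\vee=S_2$. So $\theta S_2$ and $\theta S_{-1}$ have rank two. The sequences above contain irreducible maps $N\to S_2$, $R\to S_{-1}$ and $S_2\to\omega$. Hence $\theta S_2=N$ and $\theta S_{-1}=R\oplus\omega$.

Let $M=R\oplus\omega\oplus N$ in case (V), and $M=R\oplus\omega\oplus N\oplus S_{-1}\oplus S_2$ in case (S). By Lemma \ref{crit}, it remains to see that $\theta R\in\add M$. Let $U\not\cong\omega$ be an indecomposable summand of $\theta R$. There is an irreducible map $R\to\tau^{-1}U$, so $\tau^{-1}U$ occurs in the almost split sequence starting in $R$. Thus $\tau^{-1}U\in\add M$, and so $U\in\add M$.
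\end{proof}

\begin{proof}[Proof of Corollary \ref{perfect}]
By Theorem \ref{high}, we may assume that $R$ is Gorenstein. Finite Cohen-Macaulay type ascends to $R\widehat\otimes_k\bar k$ by Lemma \ref{ascent}, and it descends from this flat extension by \cite{Wie}. Over $\bar k$, the singular Gorenstein rings of finite Cohen-Macaulay type are the simple hypersurface singularities \cite{BGS,GK,Her,Kn}.
\end{proof}

\section{Two-dimensional rings in arbitrary characteristic}

In this section we prove Theorem \ref{two}. By (A1), we may assume that $R$ is a two-dimensional complete normal domain. Then $\CM R$ is equivalent to the category of vector bundles on the punctured spectrum $U$.

\subsection{Birational models}
A \emph{model} is a normal $\mathbb{Q}$-factorial scheme $Y$, projective and birational over $\Spec R$, whose reduced exceptional divisor $B=\sum B_i$ is nonzero. We identify $Y\setminus B$ with $U$. The matrix $(B_i\cdot B_j)$ is negative definite, so $K_Y+B$ is numerically equivalent to a unique $\sum a_iB_i$ with $a_i\in\mathbb{Q}$. The ring $R$ is \emph{log terminal} if all $a_i$ are positive for one, equivalently every, regular model on which $B$ has simple normal crossings.

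For a reflexive sheaf $\F$ and a Weil divisor $D$ on $Y$, we write $\F(D)$ for the reflexive hull of $\F\otimes\O_Y(D)$.

\begin{Lem}\label{mmp}
If $R$ is log terminal, it has a model such that $B$ is irreducible, $(Y,B)$ is purely log terminal and $(K_Y+B)\cdot B<0$. Otherwise it has a model such that $(K_Y+B)\cdot B_i\geq0$ for all $i$.
\end{Lem}
\begin{proof}
Start with a regular model with simple normal crossings. By the minimal model program for excellent surfaces \cite[Theorem 1.1]{Tan}, we can successively contract curves $B_i$ with $(K_Y+B)\cdot B_i<0$, preserving $\mathbb{Q}$-factoriality, until no such curve is left. At each step, $K_Y+B$ is the pullback of its image plus a positive multiple of the contracted curve.

If all curves are contracted, this shows that $R$ is log terminal and that the model before the last contraction has the first set of properties. Otherwise we reach a model with the second property. On it we have $(\sum a_iB_i)^2=\sum a_i(K_Y+B)\cdot B_i$. By negative definiteness, not all $a_i$ are positive, so $R$ is not log terminal.
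\end{proof}

\subsection{Finite type implies log terminal}
Let $Y$ be any model, and put $L=K_Y+B$.

\begin{Lem}\label{trace}
For every reflexive sheaf $\F$ on $Y$, there is a locally split exact sequence $0\to\F\to\F'\to\F(-L)\to0$ such that $H^0(U,\F)\to H^0(U,\F')$ is radical.
\end{Lem}
\begin{proof}
Put $\cH=\mathcal{E}nd(\F)$, $N=H^0(U,\F)$ and $\Gamma=\End_R(N)=H^0(U,\cH)$. Locally split extensions of $\F(-L)$ by $\F$ are classified by the first term of the exact sequence
\[H^1(Y,\cH(L))\to H^1(U,\cH(L))\to H^2_B(Y,\cH(L)).\]
The sheaf $\cH$ is self-dual under the trace pairing. So local duality and Grothendieck duality identify the second map with the Matlis dual of the inclusion $H^0(Y,\cH(-B))\subseteq\Gamma$.

On each simple factor of $\Gamma/\rad\Gamma$, compose the reduced trace with a nonzero $k$-linear form on the centre. The sum of these maps is a functional $\lambda\colon\Gamma\to k$, which we view in $\mathbb{D}\Gamma=H^1(U,\cH(L))$. It is symmetric, and $\lambda(\gamma\Gamma)=0$ holds only for $\gamma\in\rad\Gamma$.

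If $\gamma\in H^0(Y,\cH(-B))$, the non-leading coefficients of its characteristic polynomial vanish along $B$, so they lie in $\m$. Thus $\gamma$ is nilpotent modulo $\rad\Gamma$, and $\lambda(\gamma)=0$. Hence $\lambda$ comes from a locally split extension $\F'$ on $Y$.

If $\gamma\in\Gamma$ factors through $N\to H^0(U,\F')$, the pushout along $\gamma$ of the extension on $U$ splits. This means $\lambda(\gamma\Gamma)=0$, so $\gamma\in\rad\Gamma$.
\end{proof}

\begin{Prop}\label{nec}
If $R$ is not log terminal, then it has infinite Cohen-Macaulay type.
\end{Prop}
\begin{proof}
By Lemma \ref{mmp}, choose $Y$ with $L\cdot B_i\geq0$ for all $i$. Iterating Lemma \ref{trace} gives locally split inclusions $\O_Y=\F_0\subseteq\F_1\subseteq\cdots$. Each $\F_j$ is obtained by locally split extensions from sheaves $\O_Y(-cL)$ with $c\geq0$.

We claim that every $s\in H^0(U,\F_j)$ extends to $Y$. Let $D\geq0$ be its divisor of poles, and suppose $D\neq0$. Since $D^2<0$, some component $B_i$ of $D$ satisfies $D\cdot B_i<0$. The image of $s$ in $\F_j(D)/\F_j(D-B_i)$ is nonzero. Hence $\O_Y(G)/\O_Y(G-B_i)$ has a nonzero section for some $G=D-cL$ with $c\geq0$. This sheaf is torsion-free on $B_i$. So if $r>0$ and $rG$ is Cartier, the $r$-th power of the section is a nonzero section of the line bundle $\O_Y(rG)|_{B_i}$. This contradicts $G\cdot B_i<0$ and proves the claim.

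Suppose that $\CM R=\add M$. Some power of $\rad\End_R(M)$ lies in $\m\End_R(M)$. The map $R\to H^0(U,\F_j)$ is a composite of $j$ radical maps. So for large $j$, it sends $1$ into
\[\m H^0(U,\F_j)=\m H^0(Y,\F_j)\subseteq H^0(Y,\F_j(-B)).\]
This is impossible, since $\O_Y\to\F_j$ is locally split.
\end{proof}

\subsection{The exceptional curve of a log terminal singularity}
From now on, $R$ is log terminal and $Y$ is a model as in the first part of Lemma \ref{mmp}. Put
\[L:=K_Y+B,\qquad\chi:=-L\cdot B>0,\qquad\varepsilon:=-B^2>0.\]
Consider the sheaf of graded rings $\cS=\bigoplus_{j\in\ZZ}\O_Y(jB)$, and let $t$ be the section $1$ of $\cS_1$.

We use the classification of purely log terminal pairs on excellent surfaces \cite[3.35, 3.36]{Kol}. It says that $B$ is regular. Moreover, over a singular point $y$ of $Y$, the exceptional curves of the minimal resolution form a chain of projective lines over $k(y)$. They meet transversally at $k(y)$-rational points, and the strict transform of $B$ meets one end of the chain in the same way. In particular, $y$ is a rational singularity.

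\begin{Lem}\label{local}
For each closed point $y\in B$, there are a prime divisor $C_y$ meeting $B$ only at $y$, a homogeneous element $s_y\in\cS_y$ with zero divisor $C_y$, and a homogeneous unit $\zeta\in\cS_y$ of degree $m_y\geq1$, such that
\[\cS_y/(t,s_y)=k(y)[\zeta^{\pm1}].\]
If $Y$ is regular at $y$, then $m_y=1$.
\end{Lem}
\begin{proof}
Since $R$ is complete, every non-exceptional prime divisor meets $B$ in exactly one point. If $Y$ is regular at $y$, take $C_y$ transversal to $B$.

Otherwise, let $C_y$ be the image of a curve which meets the other end of the chain transversally at a further rational point. Let $m=m_y$ be the determinant of the negative of the intersection matrix of the chain, taken over $k(y)$. The cokernel of this tridiagonal matrix is cyclic of order $m$, generated by the first basis vector, and the corner entry of its inverse is $1/m$. As the singularity is rational, its class group embeds in this cokernel \cite[Theorem 12.1]{Lip}. Hence, near $y$, the divisors $mB$ and $mC_y$ are principal and $C_y\sim jB$ for some $j$. The local intersection number of $B$ and $C_y$ is $1/m$.

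Let $s_y\in\cS_y$ be an element of degree $j$ defining $C_y$, and let $\zeta$ generate $\O_Y(mB)_y$. Then $t^m/\zeta$ and $s_y^m/\zeta^j$ are equations of $mB$ and $mC_y$. They generate an ideal of colength $m$ in $\O_{Y,y}$. The ring $\cS_y/(\zeta-1)$ is maximal Cohen-Macaulay of rank $m$ over $\O_{Y,y}$, so its ideal $(t^m,s_y^m)$ has colength $m^2$. Therefore its ideal $(t,s_y)$ has colength one, as required.
\end{proof}

Thus $\cS_y$ is a regular graded-local ring with parameters $t,s_y$, and $\cS_y/(t)$ is a graded discrete valuation ring. It follows that $\F\mapsto\bigoplus_j\F(jB)$ identifies reflexive sheaves on $Y$ with locally free graded $\cS$-modules of finite rank.

By a \emph{bundle} we mean a locally free graded $\cS/(t)$-module of finite rank; morphisms have degree zero. These are the vector bundles on the orbifold curve with underlying curve $B$ and weights $m_y$. A reflexive sheaf $\F$ on $Y$ restricts to the bundle
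\[\overline\F:=\bigoplus_j\F(jB)/\F((j-1)B).\]
For reflexive $\F,\G$ and $\cH=\mathcal{H}om(\F,\G)$, we have
\begin{equation}\label{ext}
\Ext^i(\overline\F,\overline\G)=H^i(B,\cH/\cH(-B)).
\end{equation}
For a bundle $V$, put $V(D)=V\otimes\overline{\O_Y(D)}$.

\begin{Lem}\label{serre}
\begin{enumerate}
\item Every bundle is an iterated extension of bundles $\overline{\O_Y(D)}$ with $D=\sum n_yC_y$. It is isomorphic to $\overline\F$ for some reflexive sheaf $\F$.
\item For bundles $V$ and $W$, the space $\Ext^1(V,W)$ is $k$-dual to $\Hom(W,V(L))$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Torsion-free coherent graded $\cS/(t)$-modules are locally free, so every bundle is filtered by bundles of rank one. A bundle of rank one has a nonzero rational section of degree zero. If $n_y$ is its order with respect to $s_y$, the bundle is $\overline{\O_Y(\sum n_yC_y)}$. Extensions lift to locally split extensions on $Y$ by \eqref{ext} and $H^2(Y,\cH(-B))=0$.

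(2) By (1) we may use \eqref{ext}. Applying $\mathcal{H}om(-,\omega_Y)$ to $\cH(-B)\subseteq\cH$ gives
\[\mathcal{H}om_B(\cH/\cH(-B),\omega_B)=\mathcal{E}xt^1_Y(\cH/\cH(-B),\omega_Y)=\cH^*(L)/\cH^*(L-B).\]
Now apply Serre duality on $B$.
\end{proof}

Let $m$ be a common multiple of the $m_y$. Define $\deg V$ to be $1/m$ times the degree of the line bundle $((\det V)^{\otimes m})_0$ on $B$, and let $\mu(V)=\deg V/\operatorname{rank}V$. The degree is additive on exact sequences, and it increases under proper inclusions of bundles of equal rank. So the usual theory of slope stability applies. We have
\[\mu(V(L))=\mu(V)-\chi,\qquad\mu(V(-B))=\mu(V)+\varepsilon.\]

\begin{Lem}\label{finite}
Every indecomposable bundle is stable. Up to isomorphism and the twists $V\mapsto V(jB)$, there are only finitely many of them.
\end{Lem}
\begin{proof}
Let $V$ be indecomposable and let $W\subseteq V$ be a stable subbundle of maximal slope. All subbundles of $(V/W)(L)$ have slope less than $\mu(W)$. By Lemma \ref{serre}(2), $\Ext^1(V/W,W)=0$, so $V=W$.

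Put $\langle V,W\rangle=\dim_k\Hom(V,W)-\dim_k\Ext^1(V,W)$. We claim that the functions $\langle-,W\rangle$ span a finite-dimensional vector space. By additivity and Lemma \ref{serre}(1), they lie in the span of $\langle-,\overline{\O_Y}\rangle$ and the functions $\dim_k\Hom(-,P)$, where $P$ is a simple graded module supported at a closed point $y$. There are $m_y$ such modules at $y$. For almost all $y$ we have $m_y=1$, and then the function is a multiple of the rank. This proves the claim.

Now consider stable bundles with slopes in a fixed interval $(q,q+\chi]$. For two of them, Lemma \ref{serre}(2) gives $\Ext^1(V,W)=0$. Also $\Hom(V,W)=0$ if $\mu(V)\geq\mu(W)$ and $V\not\cong W$. So for any finite set of such bundles ordered by slope, the matrix $(\langle V,W\rangle)$ is triangular with nonzero diagonal. By the claim, there are only finitely many such bundles. Finally, every bundle has a twist with slope in $(0,\varepsilon]$, and finitely many intervals of length $\chi$ cover this range.
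\end{proof}

\subsection{Log terminal implies finite type}

\begin{proof}[Proof of Theorem \ref{two}]
By (A1) and Proposition \ref{nec}, it remains to treat a log terminal $R$. By Lemmas \ref{serre} and \ref{finite}, there are reflexive sheaves $\G_1,\dots,\G_s$ such that every indecomposable bundle is isomorphic to some $\overline{\G_i(jB)}$. We show that every nonzero vector bundle on $U$ is a direct sum of copies of the $\G_i|_U$.

Extend it to a reflexive sheaf $\F$ on $Y$, of rank $r$, and put $V=\overline\F$. Let $\mu^+$ and $\mu^-$ be the largest and smallest slopes of the indecomposable summands of $V$. They lie in $\frac1{m\,r!}\ZZ$, so we may choose $\F$ with $\mu^+-\mu^-$ minimal.

We claim that $\mu^+-\mu^-\leq\varepsilon$. Otherwise, write $V=V'\oplus V''$, where $V''$ collects the summands of slope $\mu^-$. The kernel of $\bigoplus_j\F(jB)\to V''$ is locally free over $\cS$. So it comes from a reflexive sheaf $\F'$ with $\F'|_U=\F|_U$, and there is an exact sequence
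\[0\to V''(-B)\to\overline{\F'}\to V'\to0.\]
The outer terms are sums of stable bundles with slopes in $(\mu^-,\mu^+]$. Hence all summands of $\overline{\F'}$ have slopes in this interval, contradicting minimality.

Choose a direct sum $\G$ of sheaves $\G_i(jB)$ with $\overline\G\cong V$, and put $\cH=\mathcal{H}om(\F,\G)$. For $j\geq1$, the space
\[H^1\big(B,\cH(-jB)/\cH(-(j+1)B)\big)=\Ext^1(V,V(-jB))\]
is dual to $\Hom(V(-jB),V(L))$. This vanishes, since $\mu^-+j\varepsilon>\mu^+-\chi$. The theorem on formal functions gives $H^1(Y,\cH(-B))=0$.

So the isomorphism $\overline\F\cong\overline\G$ lifts to a map $\F\to\G$. By the graded Nakayama lemma, it is an isomorphism along $B$. Since $B$ contains all closed points of $Y$, we get $\F\cong\G$. Restricting to $U$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{EHconj}]
Finite Cohen-Macaulay type passes from an excellent Cohen-Macaulay local ring to its completion \cite{LW00}. By Lemma \ref{ascent}, we may thus assume that $R$ is complete with infinite residue field. If $d\geq3$, then either $e\leq2$ or Proposition \ref{equal}(2) applies. If $d=2$, then $R$ is log terminal by Theorem \ref{two}. Log terminal surface singularities are rational \cite[Section 2.2]{Kol}, and rational surface singularities have minimal multiplicity \cite[Section 23]{Lip}.
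\end{proof}

\end{document}
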